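\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Q}{\mathbf Q}
\newcommand{\0}{\mathbf 0}
\newcommand{\1}{\mathbf 1}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\D}{\mathsf D}
\newcommand{\A}{\mathsf A}
\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\im}{Im}

\title{On increasing subsequences of samples conditioned on the lower tail}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Increasing subsequences, large deviations, permutons, non-intersecting walks}

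\begin{document}
\begin{abstract}
We describe a uniform sample of $n$ points in the unit square, conditioned to have no increasing subsequence longer than $c\sqrt n$, where $0<c<2$. We compute its limit density and the limit of all its last passage times. We then show that its longest increasing subsequences converge, as a set, to the family of all curves in an explicit convex region whose slopes stay in an explicit cone.
\end{abstract}
\maketitle

\section{Introduction}

Let $Z_1,\dots,Z_n$ be independent points with the uniform law on $\Q=[0,1]^2$. A \emph{curve} is a continuous path in $\Q$ along which both coordinates are nondecreasing. Curves are always parametrized by $x+y$. For $a\le a'$ in $\Q$, let $L(a,a')$ be the largest number of sample points on a curve from $a$ to $a'$. With $\0=(0,0)$ and $\1=(1,1)$, the variable $\ell_{\max}(n)=L(\0,\1)$ is the length of the longest increasing subsequence of a uniform random permutation.

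It is classical that
\begin{equation}\label{free}
\frac{L(a,a')}{\sqrt n}\longrightarrow\sup_{\gamma:a\to a'}\int 2\sqrt{\dot x\dot y}\qquad\text{in probability},
\end{equation}
and that the longest increasing subsequences follow the diagonal, cf.\ \cite{AD,DZ1}. Deuschel and Zeitouni \cite{DZ2} and Sepp\"al\"ainen \cite{Se1} computed the large deviations of $\ell_{\max}(n)$. It is shown in \cite{DZ2} that the subsequences stay near the diagonal under an upper tail conditioning. The lower tail was obtained there by counting Young tableaux, and two questions were left open. How does the sample produce such a deviation? And where do its longest increasing subsequences then lie? See \cite[\S1 and \S4, item 2]{DZ2} and \cite[\S4]{Se2}.

This paper answers both questions for the uniform law. Fix $0<c<2$ and integers $k=k_n$ with $k/\sqrt n\to c$. Let $\PP_n$ be the law of the sample given $\ell_{\max}(n)\le k$, and put
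\begin{equation}\label{const}
b=\sqrt{\frac{4-c^2}{4+c^2}},\qquad \kappa=2(1-b^2),\qquad m=1-b^4=\kappa^2/c^2 .
\end{equation}
The answers involve two explicit functions on the open square, $\theta\in[0,\pi]$ and $r>0$, which are defined in Section 3. The set $\cL=\{0<\theta<\pi\}$ is convex. It touches the sides of $\Q$ at $(b^4,0)$, $(0,b^4)$, $(m,1)$ and $(1,m)$, and leaves out four corners. In the corners at $\0$ and $\1$ we have $\theta=\pi$, and in the other two $\theta=0$.

We first show in Theorem 1 that under $\PP_n$ the empirical measure converges to the law with density $p/m$, where
\begin{equation}\label{p}
p=1-\frac\theta\pi+\frac{\sin^2\theta}{\pi\theta}.
\end{equation}
This is the permuton limit of uniform permutations avoiding the pattern $12\cdots(k+1)$.

The conditioned sample does not behave like an i.i.d.\ sample from this density. Theorem 2 states that \eqref{free} is replaced by
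\begin{equation}\label{J}
\frac{L(a,a')}{\sqrt n}\longrightarrow\frac{\bar J(a,a')}{\sqrt m},\qquad \bar J(a,a')=\sup_{\gamma:a\to a'}\int\cN(\gamma,\dot\gamma),
\end{equation}
with an elementary function $\cN$ of $\theta$, $r$ and the velocity. At points of $\cL$ this function is \emph{linear} on the cone of directions
\begin{equation}\label{cone}
\frac{r^2}{\Lambda(\theta)}\le\frac{\dot y}{\dot x}\le r^2\Lambda(\theta),\qquad
\Lambda(\theta)=\frac{\theta^2-\sin^2\theta}{\sin\theta\,(\sin\theta-\theta\cos\theta)}>1 .
\end{equation}
The variational problem therefore has infinitely many solutions. Our main result, Theorem 3, is that the set of longest increasing subsequences converges to the set of all curves from $\0$ to $\1$ that stay in the closure of $\{\theta>0\}$ and satisfy \eqref{cone} in $\cL$. Each such curve is followed by a subsequence of exactly maximal length.

The closest earlier result is due to Basu, Ganguly and Sly \cite{BGS}. They proved, in the Poisson model, that for any fixed curve some longest subsequence leaves a thin tube around it with high probability. Their method applies to many models but does not identify a limit. For fixed $k$ the sample collapses on the antidiagonal \cite{MP,HRS}. Romik \cite{Ro} found the limit shape when neither increasing nor decreasing subsequences may be longer than $\sqrt n$. Limit shapes for the five-vertex model, whose height function is a lattice analogue of $L(\0,\cdot)$, were computed by Bethe ansatz in \cite{GKW}.

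Our proofs start from an encoding of the conditioned sample by $k$ non-intersecting walks. That such walks count permutations with $\ell_{\max}\le k$ is known \cite{Fo}, and pairs of growth diagrams were used for alternating walks in \cite{PRW}. What we exploit is that the walks record, at every point of $\Q$, the Robinson--Schensted shapes of the two quadrants at that point. Along the antidiagonal, the same walks (or their holes) appear in \cite{AFM} and in \cite{PGA}, where their density is derived semiclassically. We analyse them through recurrence coefficients, in the spirit of \cite{BD}. To reach \eqref{J} we add sources on one side of $\Q$, as is done for Hammersley's process \cite{AD,CG}, and use the queueing form of the Robinson--Schensted correspondence \cite{OC}. The sources turn out to be exactly solvable under a perturbed conditioning. We remove the perturbation by analytic continuation.

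Section 2 contains the exact identities. Theorems 1, 2 and 3 are stated and proved in Sections 3, 4 and 5, and Section 6 lists some open problems.

\section{Non-intersecting walks}

Let $\Pi$ be a Poisson process of intensity $t^2$ on $\Q$, and let $\PP$ be its law given $L(\0,\1)\le k$. Thus $\PP_n=\PP(\,\cdot\mid|\Pi|=n)$. For $s\ge0$ let $R$ be an independent Poisson process of intensity $st$ on $[0,1]$. We place $R$ just above the top side of $\Q$, on a line of small positive slope. Let $\PP^s$ be the law of $\Pi\cup R$ given that it has no increasing subsequence longer than $k$. Then $\PP^0=\PP$.

For $a\in\Q$ let $\lambda^-(a)$ and $\lambda^+(a)$ be the Robinson--Schensted shapes of the points weakly south-west and strictly north-east of $a$. Their first rows satisfy $\lambda_1^-+\lambda_1^+\le k$. A \emph{signature} is an integer vector $\mu_1\ge\dots\ge\mu_k$, and we write $|\mu|=\sum\mu_j$. Let $\mu(a)$ be the signature whose positive coordinates are the column lengths of $\lambda^-(a)$, and whose negative coordinates are minus the column lengths of $\lambda^+(a)$. For fixed $a$, almost surely under $\PP$,
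\begin{equation}\label{read}
L(\0,a)=\#\{j:\mu_j>0\},\quad L(a,\1)=\#\{j:\mu_j<0\},\quad|\Pi\cap[\0,a]|=\sum_j(\mu_j)_+ .
\end{equation}

\begin{proposition}\label{walk}
Consider a path in $\Q$ from $(0,1)$ to $(1,0)$ made of finitely many segments directed right or down. Under $\PP^s$, the trajectory of $\mu(\cdot)$ along it starts at a signature $(0,\dots,0,-1,\dots,-1)$ and ends at $0$. Each jump raises one coordinate by $1$ on a horizontal segment, and lowers one by $1$ on a vertical segment. Among all such trajectories of signatures, one with $i$ initial entries $-1$ and $j$ jumps has density proportional to $s^it^j$, with respect to Lebesgue measure for the jump positions.
\end{proposition}

\begin{proof}
We recall Fomin's growth diagram bijection \cite[\S2]{Kr}. Take a Ferrers board bounded by a down-right lattice path, with at most one rook in each row and column. Label each lattice point by the shape of the rooks south-west of it. The labels along the path begin and end with $\emptyset$. They gain at most one box at a right step, and lose at most one at a down step. Every such sequence comes from exactly one placement. The label changes at a step if and only if the corresponding column or row contains a rook. Moreover, the labels on the top and right sides of a rectangle determine the rooks inside it.

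Cut a permutation matrix along a down-right lattice path. Apply the bijection to the lower board and, after a half turn, to the upper board. Two placements form a permutation if and only if exactly one of the two labels $\lambda^-,\lambda^+$ changes at each step. Any increasing subsequence can be split at some vertex of the path into a south-west part and a north-east part. So its maximal length is the maximum of $\lambda_1^-+\lambda_1^+$ along the path.

Pairs with $\lambda_1^-+\lambda_1^+\le k$ correspond bijectively to signatures. Raising one coordinate of the signature means adding a box to $\lambda^-$ or removing one from $\lambda^+$. Hence permutations with no increasing subsequence longer than $k$ are in bijection with walks of signatures from $0$ to $0$, which raise a coordinate at right steps and lower one at down steps.

Now extend the given path upwards along the left side, past the $i$ points of $R$. These points form an increasing sequence exactly when $\lambda^+(0,1)$ is a single row of length $i$. The jump positions are the $|\Pi|+i$ abscissae and the $|\Pi|$ ordinates. The configuration has density proportional to $(st)^it^{2|\Pi|}=s^it^j$.
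\end{proof}

The walkers are at $\xi_j=\mu_j+k-j$. Put $\Delta_\mu=\det(z_i^{\xi_j})$. Multiplying $\Delta_\mu$ by $\sum z_i^{\pm1}$ sums it over the admissible steps up or down. So for $s=0$ the total weight of the trajectories from $(0,1)$ that reach $\mu$ at $(x,y)$ is the coefficient of $\Delta_\mu$ in $\Delta_0\prod_ie^{t(xz_i+(1-y)/z_i)}$, namely
\[
Z_\mu(x,y)=\det\Big([z^{\xi_j}]\,z^{k-i}e^{t(xz+(1-y)/z)}\Big)_{i,j=1}^k .
\]
For $s>0$ the initial weights contribute a factor $\prod_i(1+s/z_i)$. Write $\nu\succ\mu$ if $\nu$ is a signature with $\nu-\mu\in\{0,1\}^k$. Reading the second part of the trajectory backwards, we get
\begin{equation}\label{law}
\PP^s(\mu(x,y)=\mu)\propto Z^s_\mu(x,y)Z_\mu(y,x),\qquad Z^s_\mu=\sum_{\nu\succ\mu}s^{|\nu|-|\mu|}Z_\nu .
\end{equation}

Next, add \emph{sources} on the bottom side of $\Q$. They form a Poisson process of intensity $st$, independent of the configuration drawn from $\PP^s$, and take no part in the conditioning. Let $S(x)$ be the number of sources in $[0,x]$. Let $B(a)$ be the largest number of sources and points of $\Pi$ on a curve from $\0$ to $a$.

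\begin{proposition}\label{source}
Let $s>0$ and $a=(x,y)$. There is a random signature $\nu\succ\mu(a)$ such that $(\mu(a),\nu)$ has law proportional to
\begin{equation}\label{two}
Z_\nu(x,y)\,s^{|\nu|-|\mu|}\,Z_\mu(y,x),
\end{equation}
and $B(a)=S(x)+\#\{j:\nu_j=\mu_j>0\}$.
\end{proposition}

\begin{proof}
Fix $y$ and regard $x$ as time. List the abscissae of the points of $\Pi$ below height $y$, from bottom to top. This word is Knuth equivalent to the row word of its insertion tableau. Knuth equivalence is preserved by adding a prefix and by deleting the letters above $x$, and it preserves the longest increasing length \cite[Ch.~2--3]{Fu}. Row $i$ of the tableau lists the jump times of $\lambda_i(x)=\lambda_i^-(x,y)$. Hence $B=B_1$, where $B_i=S$ for large $i$ and
\[
B_i(x)=\max_{x'\le x}\{B_{i+1}(x')+\lambda_i(x)-\lambda_i(x')\}.
\]
So $B=S+\sum_{i\ge1}q_i$, where the numbers $q_i=B_i-B_{i+1}\ge0$ start at zero and obey the following rule. When a coordinate of $\mu$ steps from $i-1$ to $i$, $q_i$ increases by one, and the nonzero $q_l$ with the largest $l<i$, if any, decreases by one. At a source, the nonzero $q_l$ with the largest $l$, if any, decreases by one.

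We extend this system to all $i\in\mathbb Z$. Encode a pair $\nu\succ\mu$ by
\[
q_i=\#\{j:\mu_j=\nu_j=i\},\qquad \bar q_i=\#\{j:\mu_j=i,\ \nu_j=i+1\}.
\]
Every array of nonnegative integers with total $k$ encodes exactly one pair. At time $0$ choose $\nu$, given $\mu=\mu(0,y)$, with probability proportional to $s^{|\nu|-|\mu|}Z_\nu(0,y)$. Then $q_i=0$ for $i\ge1$, since $\mu$ has no positive coordinate. Now apply the rule to all indices, which does not affect $(q_i)_{i\ge1}$. The possible moves are:
\begin{itemize}
\item[(A)] a step into $i$ with $q_{i-1}>0$ moves a unit from $q_{i-1}$ to $q_i$;
\item[(B)] a step into $i$ with $q_{i-1}=0$ moves a unit from $\bar q_{i-1}$ to $q_i$, and one from $q_l$ to $\bar q_l$;
\item[(C)] the same step, when there is no $l$, makes only the first transfer;
\item[(D)] a source moves a unit from $q_l$ to $\bar q_l$;
\item[(E)] a source does nothing when $q\equiv0$.
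\end{itemize}
Let $V_x(\mu,\nu)$ be the total weight of the histories up to time $x$ that end at $(\mu,\nu)$, the sources being weighted by their probability. Then
\begin{equation}\label{fwd}
\partial_xV=-stV+t\sum_{\rm A,B,C}V+st\sum_{\rm D,E}V ,
\end{equation}
where the sums run over the predecessors of the state. This is a bounded linear equation in $\ell^1$. We check that $V=s^{|\nu|-|\mu|}Z_\nu(x,y)$ solves it.

Exactly one predecessor has the same $\nu$. It comes from (C), with $i$ the least index such that $q_i>0$, or from (E) if $q\equiv0$. In both cases it contributes $stV$, which cancels the first term. Every other move raises one coordinate of $\nu$. For each value $l+1$ taken by $\nu$ there is exactly one predecessor in which a coordinate is raised from $l$ to $l+1$. If $q_{l+1}>0$ it comes from (A). Otherwise $\bar q_l>0$, and it comes from (B), with $i$ the least index above $l$ such that $q_i>0$, or from (D) if there is no such index. Each contributes $ts^{|\nu|-|\mu|}Z_{\nu'}$, where $\nu'$ is the signature before the move. Since $\partial_xZ_\nu=t\sum_{\nu'}Z_{\nu'}$, \eqref{fwd} holds. Multiplying $V$ by the weight $Z_\mu(y,x)$ of the rest of the trajectory gives \eqref{two}.
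\end{proof}

\section{The limit density}

We begin by defining $\theta$ and $r$. For $a=(x,y)$ in the open square $\Q^\circ$, put
\begin{equation}\label{U}
w(\zeta)=\frac{\zeta-b}{\zeta(1-b\zeta)}=-\frac b\zeta+\frac{1-b^2}{1-b\zeta},\qquad
U_a(\zeta)=\kappa-xw-\frac yw+\frac{b^2}{\zeta^2w}.
\end{equation}
The function $w$ maps the upper half plane $\HH$ into itself. It is positive on $I_1=(-\infty,0)$ and $I_3=(b,1/b)$, and negative on $I_2=(0,b)$ and $I_4=(1/b,\infty)$. Up to an additive constant,
\[
U_a(\zeta)=yb\zeta-\frac{(1-x)b}\zeta+\frac{(1-y)b(1-b^2)}{\zeta-b}-\frac{x(1-b^2)}{1-b\zeta}.
\]
So for real $u$ the equation $U_a=u$ has four roots, counted with multiplicity. An odd number lie in each of $I_1,I_3$, and an even number in each of $I_2,I_4$. If one root lies in $\HH$, call it $\zeta(a,u)$. Otherwise exactly one $I_i$ contains several roots, and $\zeta(a,u)$ is the second smallest of these. This choice is continuous in $(a,u)$. It lies in $I_2$ for very negative $u$, and in $I_4$ for large $u$. Set
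\[
w(a,u)=w(\zeta(a,u)),\quad\vartheta=\arg w(a,u)\in[0,\pi],\quad
G(a,u)=u-\kappa+\int_u^\infty\Big(1-\frac{\vartheta(a,u')}\pi\Big)du' .
\]
A closed form is given in \eqref{closed}. The function $G(a,\cdot)$ is nondecreasing. Write its zero set as $[h^+(a),\kappa-h^-(a)]$, and define
\[
r(a)e^{i\theta(a)}=w(a,\kappa-h^-(a)).
\]
If the zero set is not a point then $\vartheta=0$ on it. It follows that $\theta$ is continuous. Let $\cC$ be the closure of $\{\theta>0\}$, and let $\cF=\Q\setminus\cC$.

\begin{theorem}
Under $\PP_n$, the measure $n^{-1}\sum_i\delta_{Z_i}$ converges weakly, in probability, to the measure with density $p/m$, where $p$ is given by \eqref{p}.
\end{theorem}

We first collect properties of the limit. Let $\Phi$ be one of the functions $-\log(-w)$, $-1/w$, $\log(1-s/w)$, $-\log(1-w/s)$, with $s>0$. They are analytic off $[0,\infty)$ and real for $w<0$; on $(0,\infty)$ we use their limits from above. Put
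\[
H_\Phi(a,u)=\frac1\pi\int_u^\infty\im\Phi(w(a,u'))\,du' .
\]
Let $\Gamma$ be the positively oriented circle $|1-b\zeta|=\sqrt{1-b^2}$. It crosses the real axis in $I_2$ and $I_4$, and $|w|=1$ on it. Its upper half can be deformed to the path $u\mapsto\zeta(a,u)$, run backwards. Integrating by parts, we obtain for any polynomial $F$ and any $\zeta_0\in I_4$
\begin{gather}
\frac1{2\pi i}\oint_\Gamma F(U_a)\,d\Phi(w)=\frac1\pi\int F'(u)\im\Phi(w(a,u))\,du,\label{contour}\\
H_\Phi(a,u)=\frac1\pi\im\int_{\zeta_0}^{\zeta(a,u)}(U_a-u)\,d\Phi(w).\label{Hphi}
\end{gather}
When $(a,u)$ moves by $\epsilon$, the endpoint moves from $\zeta$ to some $\zeta'$. This changes the integral by $O(|\zeta'-\zeta|\,|U_a(\zeta')-u|)=o(\epsilon)$. So, away from the singularity of $\Phi$ at $s$ if there is one, $H_\Phi$ is $C^1$ and
\begin{equation}\label{dH}
\partial_xH_\Phi=-\frac1\pi\im\int_{-1}^{w(a,u)}w\,d\Phi,\qquad
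\partial_yH_\Phi=-\frac1\pi\im\int_{-1}^{w(a,u)}\frac{d\Phi}w .
\end{equation}
For $\Phi=-\log(-w)$ this gives $\pi(G_x,G_y,G_u)=(\im w,-\im w^{-1},\vartheta)$, and \eqref{Hphi} gives
\begin{equation}\label{closed}
\pi G=\im\Big[xw+\frac{1-y}w+b\Big(\zeta+\frac1\zeta\Big)+u\log w+\kappa\log(1-b\zeta)\Big]_{\zeta=\zeta(a,u)},
\end{equation}
with principal logarithms for $\zeta\in\HH$.

\begin{lemma}\label{geom}
\textup{(a)} The sets $\{\theta>0\}$ and $\cL$ are open and convex. Near a point $(x,0)$ we have $\theta=\pi$ if $x<b^4$, and $\theta=0$ if $x>b^4$.

\textup{(b)} The functions $h^\pm$ are nonnegative and lower semicontinuous. On $\cC\cap\Q^\circ$ we have $h^-+h^+=\kappa$, and on $\{\theta>0\}$ we have $\nabla h^-=\frac{\sin\theta}\theta(r,1/r)$. On $\cF\cap\Q^\circ$ we have $h^-+h^+<\kappa$, and both $\nabla h^-$ and $-\nabla h^+$ have the form $(\omega,1/\omega)$ with $\omega>0$.

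\textup{(c)} Let $M(a)=\int\big(G(a,u)_+-(u-\kappa)_+\big)du$. Then $M_y$ is differentiable and $\partial_xM_y=p$. Also $\partial_yM_y=(1-p)/(r^2\Lambda(\theta))$ on $\cL$, and $\partial_yM_y=0$ elsewhere.
\end{lemma}

\begin{proof}
(a) By \eqref{closed}, $G$ equals $0$, $u$, $0$, $u-\kappa$ when $\zeta(a,u)$ lies in $I_1,I_2,I_3,I_4$ respectively. Hence $\theta>0$ if and only if $U_a'>0$ on $I_1$ and $U_a'<0$ on $I_3$. Likewise $\theta<\pi$ if and only if $U_a<0$ on $I_2$ and $U_a>\kappa$ on $I_4$. Convexity follows because $U_a$ is affine in $a$. For $y=0$ we have $U_a(\zeta)=\kappa+(x-b^4)/(b\zeta)+O(\zeta^{-2})$ at infinity, which gives the second claim.

(b) The first claim holds because $G$ is continuous and $u-\kappa\le G\le u$. By the description of $\{\theta>0\}$ just given, $a\in\cF$ if and only if $U_a$ fails to be monotone on $I_1$ or on $I_3$. This is also the condition for the zero set of $G$ to be more than a point. In that case the endpoints of the zero set are locally extreme values of $U_a$ on $I_1\cup I_3$. These extrema are nondegenerate, since no root has multiplicity above three. So they are smooth in $a$, with gradient $-(w,1/w)$ and $w>0$. On $\{\theta>0\}$ apply the implicit function theorem to $G$.

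(c) For all but at most one $u$, either $G\ne0$ or $G_y=0$. Thus $M_y=H_\Phi(a,u_*)$, where $\Phi=-1/w$ and $u_*$ is any zero of $G(a,\cdot)$. By \eqref{dH}, the gradient of $H_\Phi$ in $a$ is $(1-\theta/\pi,-\sin\theta\cos\theta/(\pi r^2))$. For $\theta>0$ the chain rule and (b) give the result. For $\theta=0$ the motion of $u_*$ does not contribute, because $|\partial_uH_\Phi|\le CG_u$ locally and $G_x=G_y=0$ at $(a,u_*)$.
\end{proof}

We turn to the asymptotics of \eqref{law}. From now on $t\to\infty$ and $k/t\to\kappa$. An event is \emph{negligible} if its probability is $O(t^{-N})$ for every $N$. A random quantity converges \emph{rapidly} if it is negligible for it to lie outside any fixed neighbourhood of the limit.

Substitute $z=-w$; the resulting signs cancel in \eqref{law} and \eqref{two}. For Laurent polynomials in $w$ and $v\in\mathbb Z$, define
\begin{gather*}
\langle f,g\rangle=\int_{|w|=1}f\bar g\,e^{-t(w+1/w)}\frac{|dw|}{2\pi},\\
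\A_{x,y}f(v)=[w^v]\,e^{-t(xw+(1-y)/w)}f,\qquad
\D=\frac wt\frac d{dw}-xw+\frac{1-y}w .
\end{gather*}
Then $\sum_v\A_{x,y}f\,\overline{\A_{y,x}g}=\langle f,g\rangle$ and $(v/t)\A_{x,y}f=\A_{x,y}\D f$. Let $P$ be the orthogonal projection on $\cP=\operatorname{span}(1,\dots,w^{k-1})$. For a polynomial $F$, the Cauchy--Binet formula gives the identity of formal series
\begin{equation}\label{CB}
\EE\exp\Big(\epsilon\sum_jF(\xi_j/t)\Big)=\det\nolimits_\cP\big(Pe^{\epsilon F(\D)}\big).
\end{equation}

We use standard facts on polynomials orthogonal on the circle \cite{Si}. Let $\varphi_j$ be the orthonormal polynomials, and put
\[
\varphi_j^*(w)=w^j\varphi_j(1/w),\qquad b_j=\varphi_j(0)/\varphi_j^*(0),\qquad \varrho_j=(1-b_j^2)^{1/2}.
\]
Then $b_0=1$, and $|b_j|<1$ for $j\ge1$. By Heine's formula $b_j=Z_{(1,\dots,1)}(1,0)/Z_0(1,0)$, computed with $j$ walkers, so $b_j>0$. Abbreviate $\varphi=\varphi_k$ and $\varphi^*=\varphi_k^*$. The Szeg\H o recursion and the Christoffel--Darboux formula read
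\begin{gather}
\varrho_j\varphi_j=w\varphi_{j-1}+b_j\varphi_{j-1}^*,\qquad
\varrho_j\varphi_j^*=\varphi^*_{j-1}+b_jw\varphi_{j-1},\label{Sz}\\
(1-sw)\sum_{j<k}\varphi_j(s)\varphi_j(w)=\varphi^*(s)\varphi^*(w)-\varphi(s)\varphi(w).\label{CD}
\end{gather}
Let $\D_\1$ be the operator $\D$ for $a=\1$. Integration by parts shows that it is symmetric. It raises degrees by one, so it is tridiagonal, and \eqref{Sz} gives
\begin{equation}\label{tri}
\D_\1\varphi_j=-\varrho_{j+1}\varphi_{j+1}+(j/t+b_jb_{j+1})\varphi_j-\varrho_j\varphi_{j-1}.
\end{equation}
In particular, for fixed $l$ and any $a$, the norm of $\D$ on $\operatorname{span}(w^{-l},\dots,w^{k+l})$ stays bounded. Setting $w=0$ in \eqref{tri} yields the well known discrete Painlev\'e equation
\begin{equation}\label{dP}
(j/t)\,b_j=(1-b_j^2)(b_{j-1}+b_{j+1}).
\end{equation}
The limit in the next lemma is that of the Gross--Witten model, cf.\ \cite{BDJ}. We include a short proof.

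\begin{lemma}\label{verb}
If $j/t\to\kappa'\in(0,2)$ then $b_j^2\to1-\kappa'/2$. Moreover, there is $b_*>0$ such that $b_j\ge b_*$ for all $j\le k$ and all large $t$.
\end{lemma}

\begin{proof}
Along a subsequence, $b_{j+i}\to\beta_i\in[0,1]$ for all $i\in\mathbb Z$, with $\kappa'\beta_i=(1-\beta_i^2)(\beta_{i-1}+\beta_{i+1})$. Letting $\beta_i$ approach its supremum shows that $\beta_i^2\le1-\kappa'/2$ for all $i$. Then $\beta$ is concave and bounded, hence constant, and $\beta^2$ is $0$ or $1-\kappa'/2$. In the first case \eqref{dP} bounds each ratio $b_{j+i}/b_j$. These ratios then have a nonnegative limit point with $\gamma_0=1$ and $\gamma_{i-1}+\gamma_{i+1}=\kappa'\gamma_i$. This sequence is again concave, hence constant, which contradicts $\kappa'<2$.

Finally, \eqref{dP} shows that the first $j$ with $b_j<1/2$ is at least $3t/4$. The second claim now follows from the first.
\end{proof}

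\begin{lemma}\label{gram}
For every polynomial $F$ and every continuous function $\eta$ on the unit circle,
\[
\langle\eta F(\D)\varphi,\varphi\rangle-\langle\eta F(\D)\varphi^*,\varphi^*\rangle\longrightarrow
-\frac1{2\pi i}\oint_\Gamma\eta(w)F(U_a)\,d\log w .
\]
\end{lemma}

\begin{proof}
Let $g=f_1\varphi+f_2\varphi^*$ with fixed Laurent polynomials $f_1,f_2$, and put $\hat g(\zeta)=f_1(w(\zeta))\zeta+f_2(w(\zeta))$. We claim that
\begin{equation}\label{claim}
\langle g,\varphi\rangle\to\frac1{2\pi i}\oint_\Gamma\frac{\hat g}\zeta\,d\log(1-b\zeta),\qquad
\langle g,\varphi^*\rangle\to\frac1{2\pi i}\oint_\Gamma\hat g\,d\log\Big(1-\frac b\zeta\Big).
\end{equation}
The functions $\chi_{2i}=w^{-i}\varphi_{k+2i}$ and $\chi_{2i+1}=w^{-i-1}\varphi^*_{k+2i+1}$, with indices at least $-k$, are orthonormal. By \eqref{Sz}, multiplication by $w^{\pm1}$ acts on them by five-diagonal matrices (the CMV representation, \cite[\S4.2]{Si}), and $\varphi^*=b_k\chi_0+\varrho_k\chi_{-1}$. Thus $g$ is a finite sum $\sum c_i\chi_i$, where the $c_i$ are fixed polynomials in the $b_j,\varrho_j$ with $j$ near $k$. By Lemma \ref{verb} these parameters tend to $b$ and $\varrho=\sqrt{1-b^2}$.

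The expansion uses only \eqref{Sz}, so it holds for any solution of that recursion. For the constant parameters $b,\varrho$ and $w=w(\zeta)$, one solution is $\hat\varphi_{k+i}=\zeta\omega^i$, $\hat\varphi^*_{k+i}=\omega^i$, where $\omega=\varrho/(1-b\zeta)$. Hence $\hat g=\sum(\lim c_i)\hat\chi_i$, with
\[
\frac{\hat\chi_{2i}}\zeta=\Big(\frac{\varrho^2\zeta}{(1-b\zeta)(\zeta-b)}\Big)^i,\qquad
\hat\chi_{2i+1}=\frac\varrho{\zeta-b}\,\hat\chi_{2i}.
\]
The form $\hat\chi_i\zeta^{-1}d\log(1-b\zeta)$ has no pole inside $\Gamma$ if $i<0$, and none outside if $i>0$. Its residue inside is $1$ if $i=0$. This proves the first limit in \eqref{claim}. The second follows from the isometry $g\mapsto w^kg(1/w)$ and the identity $w(1/\zeta)=1/w(\zeta)$.

From \eqref{Sz}, \eqref{tri} and the same isometry,
\[
\D\binom{\varphi}{\varphi^*}=
\begin{pmatrix}k/t+b_kb_{k+1}-xw-y/w&b_k/w-b_{k+1}\\ b_{k+1}-b_kw&(1-x)w+(1-y)/w-b_kb_{k+1}\end{pmatrix}
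\binom{\varphi}{\varphi^*}.
\]
The limit of this matrix has eigenvector $(\zeta,1)$ with eigenvalue $U_a(\zeta)$. This is checked using the identity $\zeta(w-1)=b(\zeta^2w-1)$ and its square. Also, $\D$ commutes with multiplication by a smooth function up to $O(1/t)$. So, up to $o(1)$ in norm, $F(\D)\varphi$ and $F(\D)\varphi^*$ have the form $g$ above, with $\hat g=F(U_a)\zeta$ and $\hat g=F(U_a)$. Now \eqref{claim} proves the lemma for Laurent polynomials $\eta$. The general case follows by uniform approximation, since $|w|=1$ on $\Gamma$.
\end{proof}

\begin{proposition}\label{lln}
Let $a\in\Q^\circ$. Under $\PP$, the measure $t^{-1}\sum_j\delta_{\xi_j/t}$ converges rapidly to $(1-\vartheta/\pi)du$, and $t^{-2}|\Pi\cap[\0,a]|\to M(a)$ rapidly. If $\theta(a)>0$, then $L(\0,a)/t\to h^-(a)$ and $L(a,\1)/t\to h^+(a)$ rapidly.
\end{proposition}

\begin{proof}
We have $w^{-1}\D w=\D+1/t$ and $wPw^{-1}-P=\langle\cdot,\varphi\rangle\varphi-\langle\cdot,\varphi^*\rangle\varphi^*$. By \eqref{CB}, Lemma \ref{gram} and \eqref{contour},
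\[
\EE\sum_j\Big[F\Big(\frac{\xi_j+1}t\Big)-F\Big(\frac{\xi_j}t\Big)\Big]
=\langle F(\D)\varphi,\varphi\rangle-\langle F(\D)\varphi^*,\varphi^*\rangle\to\int F'\Big(1-\frac\vartheta\pi\Big)du .
\]
By induction on the degree, the moments of the empirical measure have the right limiting means. By \eqref{CB}, each cumulant of $\sum F(\xi_j/t)$ is a finite sum of traces of bounded operators on $\cP$, so it is $O(t)$. The central moment of order $2N$ is then $O(t^N)$. Hence the moments of the empirical measure converge rapidly. So does the measure itself, since the limit has compact support.

As $\mu_j=\xi_j-k+\#\{i:\xi_i\ge\xi_j\}$, it follows that $\max_j|\mu_j/t-G(a,\xi_j/t)|\to0$ rapidly. The remaining claims follow from \eqref{read}, because $\int G_+(1-G_u)du=M$, and because $G$ has a single zero when $\theta>0$.
\end{proof}

\begin{lemma}\label{depois}
One can choose $t=t_n$ so that $k/t\to\kappa$, $n/t^2\to m$ and $\liminf t\,\PP(|\Pi|=n)>0$.
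\end{lemma}

\begin{proof}
Since $|\Pi|=|\mu(\1)|$, \eqref{CB} and \eqref{tri} give $\EE|\Pi|=t\sum_{j<k}b_jb_{j+1}$ and $\operatorname{Var}|\Pi|=t^2\varrho_k^2\le t^2$. If $k/t\to\kappa'\in(0,2)$, then $\EE|\Pi|/k^2\to1/\kappa'-1/4$ by Lemma \ref{verb}. As $1/\kappa-1/4=1/c^2$, we can choose $t$ with $\EE|\Pi|=n$ and $k/t\to\kappa$.

The number $u_j$ of permutations of length $j$ with $\ell_{\max}\le k$ is the $2j$-th absolute moment of the trace of a Haar unitary $k\times k$ matrix \cite{Ra}. So $u_j$ is log-convex. Let $f_j=\PP(|\Pi|=j)\propto t^{2j}u_j/j!^2$. Then $(j+1)^2f_{j+1}/f_j$ is nondecreasing. At a maximum point $n_0$ of $f$, this gives
\[
f_{n_0+d}\ge f_{n_0}e^{-Cd^2/n_0}\qquad\text{for }|d|\le n_0/2 .
\]
Chebyshev's inequality shows that $tf_{n_0}$ is bounded below, and then that $n_0\sim n$. Hence $[n_0-t,n_0+t]$ has probability bounded below. By Chebyshev's inequality again $n_0=n+O(t)$, so $tf_n$ is bounded below.
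\end{proof}

From now on $t=t_n$. Rapid convergence under $\PP$ then implies convergence in probability under $\PP_n$.

\begin{proof}[Proof of Theorem 1]
By Proposition \ref{lln}, the empirical distribution function tends to $M/m$ in $\Q^\circ$. The conditioning involves only the relative order of the points, so the abscissae are still i.i.d.\ uniform, and so are the ordinates. The limit thus has uniform marginals and does not charge $\partial\Q$. Its density is $p/m$ by Lemma \ref{geom}(c).
\end{proof}

The law $\PP$ is invariant under the reflections in the two diagonals. Since \eqref{p} is strictly decreasing in $\theta$, they preserve $\theta$. With Lemma \ref{geom}(a), this gives the picture described in the introduction. By Lemma \ref{geom}(b) and Proposition \ref{lln}, each reflection replaces $r$ by $1/r$ on $\cL$.

\section{The variational problem}

For $0<\theta<\pi$, $0\le\psi<\pi-\theta$ and $\alpha=\pi-\theta-\psi$, put
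\begin{equation}\label{g}
g_+=\frac{\sin\psi}{\sin\alpha}\,\frac{\pi-\alpha}\pi+\frac{\sin\theta}\theta\,\frac{\pi-\psi}\pi,\qquad
g_-=\frac{\sin\alpha}{\sin\psi}\,\frac\psi\pi+\frac{\sin\theta}\theta\,\frac\alpha\pi .
\end{equation}
Both equal $\sin\theta/\theta$ at $\psi=0$. For $a\in\cL$ and $v\in[0,\infty)^2$, define
\begin{equation}\label{N}
\cN(a,v)=\inf_\psi\big\{g_+\min(rv_1,v_2/r)+g_-\max(rv_1,v_2/r)\big\}.
\end{equation}
Set $\cN=2\sqrt{v_1v_2}$ where $\theta=0$. Set $\cN=0$ where $\theta=\pi$, and on $\partial\Q$. Let $\bar J$ be as in \eqref{J}.

\begin{theorem}
Under $\PP_n$,
\[
\sup_{a\le a'}\Big|\frac{L(a,a')}{\sqrt n}-\frac{\bar J(a,a')}{\sqrt m}\Big|\longrightarrow0\qquad\text{in probability}.
\]
On $\cL$ we have $\bar J(\0,\cdot)=h^-$ and $\cN(a,v)\le\nabla h^-(a)\cdot v$. For $v\ne0$, equality holds if and only if $v$ lies in the cone \eqref{cone}.
\end{theorem}

We first compute the limit of $B$ under $\PP^s$, and then transfer the information to $\PP$. Both steps need the following bound.

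\begin{lemma}\label{bound}
There is a domain $\mathcal O\subset\mathbb C$ containing $[0,\infty)$ on which $\varphi^*\neq0$, and on which $\sum_{j\le k}|\varphi_j(s)|^2/|\varphi^*(s)|^2$ is locally bounded, uniformly in large $t$.
\end{lemma}

\begin{proof}
In the unit disc this follows from \eqref{CD}. Let $K$ be the closed disc with diameter $[b_*,1/b_*]$. The points $s$ for which $sK$ lies in the open right half plane form a sector around $(0,\infty)$. For such $s$ let $f_j=\varphi_j(s)/\varphi_j^*(s)$. Then $f_0=1$ and $f_j=(sf_{j-1}+b_j)/(1+b_jsf_{j-1})$. The map $z\mapsto(z+b_j)/(1+b_jz)$ sends the right half plane into $K$. So $f_j\in K$ for all $j\le k$, and \eqref{Sz} gives $|\varphi^*_{j-1}(s)|\le(1-b_*^2)^{1/2}|\varphi_j^*(s)|$. The sum is thus dominated by a geometric series.
\end{proof}

For $a\in\cL$ define $\beta^s(a)=sx+H_\Phi(a,\kappa-h^-(a))$, where $\Phi=-\log(1-w/s)$. Let $\theta,\alpha,\psi$ be the angles of the triangle with vertices $0,s,re^{i\theta}$, in this order. Then $\im\Phi(re^{i\theta})=\alpha$ and $s=r\sin\psi/\sin\alpha$. By \eqref{dH}, $\pi\partial_xH_\Phi=r\sin\theta-s\alpha$ and $\pi\partial_yH_\Phi=\psi/s$. With Lemma \ref{geom}(b), this gives
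\begin{equation}\label{grad}
\nabla\beta^s=(rg_+,g_-/r).
\end{equation}
As $s$ runs over $(0,\infty)$, the angle $\psi$ runs over $(0,\pi-\theta)$.

\begin{proposition}\label{Blim}
Under $\PP^s$ with sources, $B/t\to\beta^s$ rapidly, uniformly on compact subsets of $\cL$. The estimates are uniform for $s$ in compact subsets of $(0,\infty)\setminus\{1\}$.
\end{proposition}

\begin{proof}
Since $B$ is monotone it suffices to treat one point $a$. Put $\sigma=1-s/w$, $\eta=s/(s-w)$, $\chi=\varphi^*/w$ and $f=\varphi(s)/\varphi^*(s)$. By \eqref{CD} and Lemma \ref{bound}, the vectors
\[
e=\sum_{j<k}\frac{\varphi_j(s)}{\chi(s)}\varphi_j=\frac{s(\varphi^*-f\varphi)}{1-sw},\qquad
e'=\sum_{j<k}\frac{\varphi_j(1/s)}{\varphi(1/s)}\varphi_j=\eta\,(f\varphi^*-\varphi)
\]
have bounded norm. The space $\sigma\cP$ consists of the elements of $\cP\oplus\mathbb C\chi$ that vanish at $s$. Similarly, $(1-sw)\cP$ consists of the elements of $\cP\oplus\mathbb C\varphi$ that vanish at $1/s$. Both sums are orthogonal. Hence $W=P\sigma|_\cP$ is invertible, and
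\begin{equation}\label{rank}
\sigma W^{-1}P=P-\langle\cdot,e\rangle\chi,\qquad W^{-1}P\sigma=P-\langle\cdot,\varphi\rangle e' .
\end{equation}
As $s\ne1$, the first identity shows that $W^{-1}$ is bounded.

Take $(\mu,\nu)$ from Proposition \ref{source}, and put $\xi'_j=\nu_j+k-j$. The middle factor in \eqref{two}, with the constraint $\nu\succ\mu$, equals $\det(1_{\xi'_j=\xi_i}+s1_{\xi'_j=\xi_i+1})$. So the Cauchy--Binet formula applies. The formal moment generating functions of
\[
\sum_jF(\xi_j/t),\qquad\sum_jF(\xi_j'/t),\qquad\sum_{j:\nu_j>\mu_j}F(\xi_j/t)
\]
are $\det_\cP(W^{-1}PV)$, with $V$ equal to $e^{\epsilon F(\D)}\sigma$, $\sigma e^{\epsilon F(\D)}$ and $1-se^{\epsilon F(\D)}w^{-1}$ respectively. As before, all cumulants are $O(t)$. By \eqref{rank}, the mean of the first sum differs by $O(1)$ from its mean under $\PP$. So the $\xi_j/t$ still have limit density $1-\vartheta/\pi$. Again by \eqref{rank},
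\begin{align*}
\EE^s\sum_j\big[F(\xi'_j/t)-F(\xi_j/t)\big]&=\langle F(\D)\chi,e\rangle-\langle F(\D)e',\varphi\rangle\\
&=-\langle\eta F(\D)\varphi^*,\varphi^*-f\varphi\rangle-\langle\eta F(\D)(f\varphi^*-\varphi),\varphi\rangle+O(1/t).
\end{align*}
The terms containing $f$ cancel, and Lemma \ref{gram} applies. Since $-\eta\,d\log w=d\log\sigma$, \eqref{contour} shows that the limit is $\pi^{-1}\int F'\arg(1-s/w)\,du$.

Thus the walkers with $\nu_j>\mu_j$ have limit density $\pi^{-1}\arg(1-s/w)$. By subtraction, those with $\nu_j=\mu_j$ have limit density $-\pi^{-1}\arg(1-w/s)$. As in Proposition \ref{lln}, the walkers with $\mu_j>0$ are those beyond a threshold that converges rapidly to $\kappa-h^-(a)$. The formula for $B$ in Proposition \ref{source} completes the proof.
\end{proof}

\begin{proposition}\label{transfer}
Let $0<\delta<1$, and let $E=E_t$ be events determined by $\Pi\cap([\delta,1]\times[0,\delta])$. Suppose that $E$ is negligible under $\PP^s$, uniformly for $s$ in a nondegenerate compact interval $I\subset(0,\infty)$. Then $E$ is negligible under $\PP$.
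\end{proposition}

\begin{proof}
Apply Proposition \ref{walk} to a path that passes through $(\delta,\delta)$ and $(1,\delta)$. The trajectory after $(\delta,\delta)$ gives the shapes $\lambda^-$ on the top and right sides of the rectangle, so it determines $E$. Given $\mu=\mu(\delta,\delta)$, its law does not depend on $s$. By \eqref{law},
\begin{equation}\label{tilt}
\PP^s(E)=\frac{\EE[1_ET_s]}{\EE\,T_s},\qquad T_s=\frac{Z^s_\mu(\delta,\delta)}{Z_\mu(\delta,\delta)} .
\end{equation}
Here $T_s$ is a polynomial in $s$, and we now let $s\in\mathcal O$.

On the diagonal, $\A_{\delta,\delta}$ is an isometry into $\ell^2(\mathbb Z)$, and $\PP(\mu)\propto Z_\mu^2$. Up to common signs, $(Z_\mu)$ and $(Z^s_\mu)$ are the Pl\"ucker coordinates of the images of $\cP$ and $\sigma\cP$. The space $\sigma\cP$ has the basis $\varphi_j-s\varphi_j(s)\chi/\varphi^*(s)$, $j<k$. Its matrix of inner products with the $\varphi_j$ is the identity. Computing its Gram determinant, we find that $\EE\,T_s\ne0$ and
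\[
\frac{\EE|T_s|^2}{|\EE\,T_s|^2}=\frac{\sum|Z_\mu^s|^2\sum Z_\mu^2}{|\sum Z^s_\mu Z_\mu|^2}
=1+|s|^2\sum_{j<k}\frac{|\varphi_j(s)|^2}{|\varphi^*(s)|^2}.
\]
By Lemma \ref{bound}, the ratio in \eqref{tilt} is analytic and uniformly bounded on a fixed bounded domain containing $0$ and $I$. The two-constants theorem gives $\PP(E)\le C(\sup_{s\in I}\PP^s(E))^\omega$. Here $\omega>0$ is the harmonic measure of $I$ seen from $0$, which does not depend on $t$.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We show that $L/t\to\bar J$ rapidly under $\PP$, in the uniform norm. Suppose this fails. Along a subsequence we can then pick configurations for which $L/t$ stays away from $\bar J$, and which eventually avoid each member of any given countable family of negligible events. We use the events in Proposition \ref{lln} and those listed below, with rational parameters, together with their images under the two reflections. We will show that $L/t\to\bar J$ along a further subsequence, which is a contradiction.

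\emph{Step 1: compactness.} For the unconditioned process and a rectangle $[a,a']$ of area $A$, the event $|L(a,a')/t-2\sqrt A|>\epsilon$ is negligible \cite{DZ2,Se1}. By Harris' inequality, conditioning on the decreasing event $L(\0,\1)\le k$ can only lower the probability of an increasing event. So $L(a,a')/t>2\sqrt A+\epsilon$ is negligible under $\PP$.

Applied to thin strips, this bound shows that $L/t$ converges uniformly, along a subsequence, to a continuous function $\sd$ with
\begin{equation}\label{dom}
\sd(a,a+v)\le2\sqrt{v_1v_2}.
\end{equation}
It also shows that moving the endpoints by $\epsilon$, inside a square of side $\delta$, changes $\sd$ by $O(\sqrt{\epsilon\delta})$. The function $\sd$ is superadditive. Taking limits of optimal curves, any $a\le a'$ are joined by a curve along which $\sd$ is additive.

\emph{Step 2: the set $\cF$.} By Proposition \ref{lln}, $\sd(\0,\cdot)=h^-$ and $\sd(\cdot,\1)=h^+$ on $\cC\cap\Q^\circ$. We claim that
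\begin{equation}\label{sub}
\sd(\0,\cdot)\le h^-,\qquad\sd(\cdot,\1)\le h^+\qquad\text{on }\Q^\circ .
\end{equation}
If the first inequality fails, then for some $\epsilon>0$ and $a_0\in\Q^\circ$ the function $\sd(\0,\cdot)-(1+\epsilon)h^-$ has a positive maximum on $\Q^\circ\cap[\0,a_0]$. The maximum point $a$ lies in $\cF$. There are arbitrarily small $v\ne0$ with $\sd(\0,a)=\sd(\0,a-v)+\sd(a-v,a)$. For these,
\[
(1+\epsilon)\big(h^-(a)-h^-(a-v)\big)\le2\sqrt{v_1v_2}\le\nabla h^-(a)\cdot v
\]
by Lemma \ref{geom}(b), which is impossible. The second inequality is proved in the same way.

Next, condition on the points outside $[a,a']$, and suppose that they alone satisfy $L(\0,a')+L(a,\1)+3t\sqrt A\le k$. The points inside then form a Poisson process conditioned on an event that contains $\{L(a,a')\le3t\sqrt A\}$. So it is negligible that this inequality holds while $L(a,a')/t<2\sqrt A-\epsilon$. By \eqref{sub} and Lemma \ref{geom}(b), equality therefore holds in \eqref{dom} for all small rectangles near any point of $\cF\cap\Q^\circ$.

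\emph{Step 3: the set $\cL$.} Let $[a_1,a_2]\subset\cL$ lie below the diagonal, and let $\partial$ be the union of its left and bottom sides. Almost surely $B(a_2)=\max_{a\in\partial}\{B(a)+L(a,a_2)\}$. Fix $s_0\ne1$ and consider the event
\[
\Big|\beta^{s_0}(a_2)-\max_{a\in\partial}\{\beta^{s_0}(a)+L(a,a_2)/t\}\Big|>\epsilon .
\]
By Proposition \ref{Blim} it is negligible under $\PP^s$, uniformly for $s$ near $s_0$. By Proposition \ref{transfer} it is negligible under $\PP$. By continuity, for all such rectangles and all $s>0$,
\begin{equation}\label{Buse}
\beta^s(a_2)=\max_{a\in\partial}\{\beta^s(a)+\sd(a,a_2)\}.
\end{equation}

Put $T(\theta)=1-\theta\cot\theta$. This is a power series in $\theta^2$ with no constant term and positive coefficients. Differentiating \eqref{g} in $\psi$ gives
\[
\frac{\pi g_+'}{\sin\theta}=T'(\theta+\psi)-\frac{T(\theta)}\theta>0,\qquad
\frac{\pi g_-'}{\sin\theta}=-T'(\psi)-\frac{T(\theta)}\theta<0 .
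\]
So $\Sigma(\psi)=-g_+'/g_-'$ is continuous and tends to infinity as $\psi\to\pi-\theta$. Its value at $0$ is $\theta T'(\theta)/T(\theta)-1=\Lambda(\theta)>1$.

Fix $a_0\in\cL$ off the diagonal. We claim that
\begin{equation}\label{local}
\delta^{-1}\sd(a-\delta v,a)\to\cN(a_0,v)\qquad\text{as }a\to a_0,\ \delta\to0 .
\end{equation}
By reflection we may assume that $a_0$ lies below the diagonal. By Step 1 the left sides are equicontinuous in $v$. Let $\mathsf e$ be a limit point.

Apply \eqref{Buse} to $[a-\delta v,a]$. It shows that $\mathsf e(v')\le\nabla\beta^s(a_0)\cdot v'$ for all $s$ and $v'$. It also shows that, for each $s$, equality holds at some $v'$ on the top or right side of $[\0,v]$. At that $v'$ the derivative in $s$ must vanish. So $v'$ has slope $r^2\Sigma(\psi)$, by \eqref{grad}. If $v$ itself has this slope then $v'=v$, and therefore
\[
\mathsf e(v)=\nabla\beta^s(a_0)\cdot v=\inf_{s'}\nabla\beta^{s'}(a_0)\cdot v .
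\]
This proves \eqref{local} for all slopes above $r^2\Lambda$. Letting $\psi\to0$, we see that the limit on the ray of slope $r^2\Lambda$ is $\nabla h^-\cdot v$.

The reflection in the antidiagonal preserves the triangle below the diagonal, and gives the same conclusions for slopes at most $r^2/\Lambda$. Inside the cone, superadditivity gives $\mathsf e(v)\ge\nabla h^-\cdot v$. On the other hand, \eqref{Buse} and its reflection give $\mathsf e\le\cN(a_0,\cdot)$, and the choice $\psi=0$ gives $\cN\le\nabla h^-\cdot v$. This proves \eqref{local}.

It also proves that $\cN=\nabla h^-\cdot v$ on the cone. This equality extends to the diagonal by continuity. Outside the cone the inequality is strict, because the expression in \eqref{N} has negative derivative at $\psi=0$.

\emph{Step 4: conclusion.} Let $\sd$ be additive along a curve $\gamma$ from $a$ to $a'$. The function $\tau\mapsto\sd(a,\gamma(\tau))$ is Lipschitz. Its derivative is almost everywhere at most $\cN(\gamma,\dot\gamma)$, for the following reasons.
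\begin{itemize}
\item Where $\theta=0$, and along $\partial\Q$, use \eqref{dom}.
\item In $\cL$, off the diagonal, use \eqref{local}.
\item At the remaining points the derivative is $\nabla h^-\cdot\dot\gamma$. This vanishes where $\theta=\pi$. On the diagonal $r=1$ and $\dot x=\dot y$ almost everywhere, so it equals $\cN$.
\end{itemize}
Hence $\sd\le\bar J$.

Conversely, for any curve $\gamma$, superadditivity and Steps 2 and 3 show that the derivative is almost everywhere at least $\cN(\gamma,\dot\gamma)$, except possibly on the diagonal and on $\partial\cC$. These two sets have measure zero. So almost every small translate of a compact piece of $\gamma\cap\Q^\circ$ spends zero time in them. Furthermore $\cN$ is lower semicontinuous in $\Q^\circ$. Indeed it is continuous on $\cL$, and the Cauchy--Schwarz inequality gives $\sqrt{g_+g_-}\ge(1-\theta/\pi)\sin\theta/\theta$, which covers the points with $\theta=0$. Fatou's lemma and the continuity of $\sd$ now give $\sd\ge\bar J$.

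Thus $\sd=\bar J$, as required. The same steps, applied to any sequence of configurations avoiding the negligible events, give the other assertions of the theorem.
\end{proof}

\section{The longest increasing subsequences}

Let $\mathcal G_n$ be the set of curves from $\0$ to $\1$ that pass through $\ell_{\max}(n)$ sample points. Let $\mathcal K$ be the set of curves from $\0$ to $\1$ that stay in $\cC$ and satisfy \eqref{cone} at almost every time spent in $\cL$. Curves are compared in the uniform distance.

\begin{theorem}
Under $\PP_n$, the Hausdorff distance between $\mathcal G_n$ and $\mathcal K$ tends to zero in probability.
\end{theorem}

Theorem 2 only provides subsequences of length $\ell_{\max}(n)-o(\sqrt n)$ near a given maximizer. To reach the exact length we identify the rightmost and leftmost optimal curves. Define
\[
\cX(x,y)=\int_0^x(1-p(x',y))\,dx'=x-M_y,\qquad\cY(x,y)=\cX(y,x).
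\]
By Lemma \ref{geom}(c), $\nabla\cX=(1-p)(1,-1/(r^2\Lambda))$ on $\cL$. The gradient is $(1,0)$ where $\theta=\pi$, and zero where $\theta=0$. So \eqref{cone} says precisely that $\cX$ and $\cY$ do not decrease along the curve.

The function $\cX$ is $1$-Lipschitz in $x$ and nonincreasing in $y$, so it extends continuously to $\Q$. It is constant on the left and right sides, because the marginals are uniform. By Lemma \ref{geom}(a), $\cX(x,0)=x$ for $x\le b^4$. Hence $\cX$ and $\cY$ are nondecreasing along the whole of any curve that satisfies \eqref{cone} in $\cL$.

\begin{lemma}\label{max}
A maximizer for $\bar J(\0,a)$ satisfies \eqref{cone} in $\cL$, and can leave the bottom side only at an abscissa at most $b^4$. Every maximizer for $\bar J(\0,\1)$ belongs to $\mathcal K$.
\end{lemma}

\begin{proof}
Along a maximizer, $\cN=\nabla h^-\cdot\dot\gamma$ almost everywhere in $\cL$. So \eqref{cone} holds by Theorem 2. Near $(x,0)$ with $x>b^4$ we have $\cN=2\sqrt{v_1v_2}$. A curve that leaves the bottom side there is strictly improved by a short chord. By symmetry, a maximizer from $\0$ to $\1$ avoids $\cF\cap\partial\Q$. It avoids $\cF\cap\Q^\circ$ by \eqref{sub} and Lemma \ref{geom}(b), since $\bar J(\0,\1)\ge\kappa$.
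\end{proof}

Call a curve from $\0$ to $a$ a \emph{geodesic} if it contains $L(\0,a)$ sample points. An initial piece of a geodesic is a geodesic, and may be replaced by any other geodesic with the same endpoint. Let $X(a)$ be the largest $x'$ such that some geodesic to $a$ passes through $(x',0)$, and call such a geodesic \emph{rightmost}. Define $Y(a)$ and \emph{leftmost} geodesics symmetrically.

By the replacement property, $X$ is nondecreasing along every geodesic. It is constant along a rightmost geodesic from $(X(a),0)$ on. If $a'$ is south-east of $a$, every geodesic to $a'$ meets this part of a rightmost geodesic to $a$. Hence $X(a')\ge X(a)$.

\begin{proposition}\label{X}
$\EE_n\int_\Q|X-\cX|\to0$, and likewise $\EE_n\int_\Q|Y-\cY|\to0$.
\end{proposition}

\begin{proof}
Consider any sequence of samples with $L/t\to\bar J$ uniformly. Let $a_n\to a=(x,y)$, where $y>0$ or $a\in\cC$. Then
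\begin{equation}\label{upper}
\limsup X(a_n)\le\cX(a).
\end{equation}
Indeed, let $x'$ be the left side. A limit of rightmost geodesics passes through $(x',0)$, and it is a maximizer by Step 4 above. By Lemma \ref{max} and Lemma \ref{geom}(a), $x'\le b^4$. So $x'=\cX(x',0)\le\cX(a)$.

By Theorem 2, it follows that $\EE_n\int(X-\cX)_+\to0$. Since $\int_0^1(x-\cX)dy=mx$, it remains to show that
\begin{equation}\label{mean}
\limsup\int_0^1\EE_n[x-X(x,y)]\,dy\le mx .
\end{equation}

We expand Proposition \ref{source} to first order in $s$, with $t$ and $k$ fixed. A single source at $x'$ raises the passage time to $a$ exactly when $x'\le X(a)$. So $\EE^s[B(a)-L(\0,a)]=st\,\EE X(a)+o(s)$. On the other hand,
\[
B(a)-L(\0,a)=S(x)-\#\{j:\nu_j>\mu_j>0\}.
\]
Let $\mu^{\pm j}$ be $\mu$ with its $j$-th coordinate changed by $\pm1$, and set $Z=0$ on vectors that are not signatures. The normalization $\mathcal Z=\sum_\mu Z_\mu(x,y)Z_\mu(y,x)$ does not depend on $a$. We obtain
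\[
t\,\EE[x-X(a)]=\frac1{\mathcal Z}\sum_\mu\sum_{j:\mu_j>0}Z_{\mu^{+j}}(x,y)Z_\mu(y,x)
=\frac1t\,\partial_y\,\EE\sum_j(\mu_j-1)_+ .
\]
The last step uses $\partial_yZ_\mu(x,y)=-t\sum_jZ_{\mu^{+j}}(x,y)$ and $\partial_yZ_\mu(y,x)=t\sum_jZ_{\mu^{-j}}(y,x)$.

Let $\pi_n$ be the unconditioned probability that $\ell_{\max}(n)\le k$. Integrate the last identity in $y$, multiply by $t\sum_n\pi_nt^{2n}/n!$, and compare the coefficients of $t^{2n+2}$. With the same $k$ on both sides, and using \eqref{read},
\begin{equation}\label{ratio}
\int_0^1\EE_n[x-X]\,dy=\frac{\pi_{n+1}}{(n+1)\pi_n}\,\EE_{n+1}\sum_j(\mu_j(x,1)-1)_+\le\frac{\pi_{n+1}}{\pi_n}\,x .
\end{equation}
Call a location \emph{blocked} if adding it to the sample creates an increasing subsequence of length $k+1$. For any rectangle $D$, exchangeability and Theorem 1 give
\begin{equation}\label{block}
\EE_n\operatorname{area}\{a\in D\text{ not blocked}\}=\frac{\pi_{n+1}}{\pi_n}\Big(\frac1m\int_Dp+o(1)\Big).
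\end{equation}
Taking $D\subset\cF$, where $p=1$, we get $\limsup\pi_{n+1}/\pi_n\le m$. With \eqref{ratio}, this proves \eqref{mean}.
\end{proof}

\begin{proof}[Proof of Theorem 3]
For small $\delta$, $p$ vanishes on $D_\delta=[1-2\delta,1-\delta]^2$. By \eqref{block}, with probability tending to one this square contains a blocked point. Such a point lies on a curve of $\mathcal G_n$. In view of Theorem 2 and Proposition \ref{X}, it suffices to consider a deterministic sequence of samples such that:
\begin{itemize}
\item $L/t\to\bar J$ uniformly, and $(X,Y)\to(\cX,\cY)$ in $L^1(\Q)$;
\item for each small rational $\delta$, eventually some curve of $\mathcal G_n$ meets $D_\delta$;
\item $\mathcal G_n$ converges in the Hausdorff distance to a compact set $\mathcal G$.
\end{itemize}
We must show that $\mathcal G=\mathcal K$. The elements of $\mathcal G$ are maximizers, so $\mathcal G\subset\mathcal K$ by Lemma \ref{max}.

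Convergence in $L^1$ and the monotonicity of $X$ give $\liminf X(a_n)\ge\cX(a)$ whenever $a_n\to a\in[0,1)^2$. With \eqref{upper} and symmetry,
\begin{equation}\label{cont}
(X,Y)(a_n)\to(\cX,\cY)(a)\qquad\text{if }a_n\to a\in\cC\cap[0,1)^2 .
\end{equation}

Fix $\gamma\in\mathcal K$. We build an element of $\mathcal G_n$ backwards, steering it towards $\gamma$. Start with the final piece of a curve of $\mathcal G_n$, from a point $a_0\in D_\delta$ to $\1$. Given $a_i$, compare it with the point of $\gamma$ that has the same value of $x+y$. If $a_i$ is to the north-west, follow a rightmost geodesic to $a_i$ backwards for time $1/n$. Otherwise follow a leftmost one. Call the new point $a_{i+1}$, and continue until $\0$ is reached. By the replacement property the resulting curve lies in $\mathcal G_n$.

Let $\gamma_\delta\in\mathcal G$ be a limit of these curves. Suppose that $\gamma_\delta$ is strictly north-west of $\gamma$ on a compact interval of times in $(0,2-4\delta)$. Then, for large $n$, the points $a_i$ in this interval are off the bottom side and only rightmost geodesics are used. So $X(a_i)$ is constant there. By \eqref{cont}, $\cX\circ\gamma_\delta$ is constant on the interval.

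Now let $\tilde\gamma\in\mathcal G$ be a limit point of $\gamma_\delta$ as $\delta\to0$. Then $\cX\circ\tilde\gamma$ is constant on every interval where $\tilde\gamma$ is strictly north-west of $\gamma$. In the same way, $\cY\circ\tilde\gamma$ is constant on every interval where $\tilde\gamma$ is strictly south-east of $\gamma$.

Suppose that $\tilde\gamma(\tau)$ is strictly north-west of $\gamma(\tau)$. Let $\tau'>\tau$ be the next time at which the two curves meet. Then
\[
\cX(\tilde\gamma(\tau))=\cX(\gamma(\tau'))\ge\cX(\gamma(\tau)).
\]
The convex set $\cC$ contains $\tilde\gamma(\tau)$, $\gamma(\tau)$, $\0$ and $\1$. So the open segment from $\tilde\gamma(\tau)$ to $\gamma(\tau)$ lies in its interior, which is $\{\theta>0\}$. Along that segment $\cX$ is strictly increasing, and we have a contradiction. The south-east case is excluded in the same way. Hence $\gamma=\tilde\gamma\in\mathcal G$.
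\end{proof}

\section{Open problems and remarks}

\noindent 1) Theorem 3 describes all longest increasing subsequences together. One may also pick one of them uniformly at random. Its limit should be selected inside $\mathcal K$ by an entropy, which we have not computed.

\medskip\noindent 2) Theorem 1 shows that the corners at $\0$ and $\1$ contain $o(n)$ points. We expect that their compact subsets contain none with high probability, but we have not proved this.

\medskip\noindent 3) The expressions \eqref{p}, \eqref{cone} and \eqref{N} depend on $c$ only through $\theta$ and $r$. This suggests that they also describe conditioned samples from a non-uniform density, after scaling by the local intensity. Proposition \ref{walk} uses uniformity in an essential way, so our proofs do not cover that case.

\medskip\noindent 4) The conditioning studied here selects one family of Young diagrams. What is the limit of a uniform permutation whose Robinson--Schensted shape, scaled by $\sqrt n$, is an arbitrary prescribed diagram? The square is treated in \cite{Ro}.

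\end{document}
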